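\documentclass{article}
\usepackage{amsmath, amsfonts, amssymb, amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Err}{\mathcal{E}}
\begin{document}

\title{Invariant Measures of Every Density for Periodic Exclusion Processes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
When the rates of an asymmetric exclusion process depend on position, its nonreversible invariant measures usually have no formula. It has not been known whether there is one of each density, or whether some densities separate into two phases. We show that no separation occurs for nearest-neighbor rates that are periodic and biased to the right. For each density there is exactly one periodic invariant measure, and it attracts every periodic initial distribution of that density. The flux is a strictly concave function of the density. The same results are proved for the totally asymmetric $K$-exclusion process, where they were open even for constant rates.
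\end{abstract}

\section{Introduction}
Fix an integer $K\ge1$ and rates $p_x>0$, $q_x\ge0$, $x\in\Z$, with a common period $m$. We study the process on $\{0,\dots,K\}^{\Z}$ whose generator acts on functions of finitely many coordinates by
\begin{align*}
\Omega f(\eta)={}&\sum_x p_x1\{\eta(x)>0,\ \eta(x+1)<K\}[f(\eta_{x,x+1})-f(\eta)]\\
&+\sum_x q_x1\{\eta(x+1)>0,\ \eta(x)<K\}[f(\eta_{x+1,x})-f(\eta)].
\end{align*}
Here $\eta_{x,y}$ is $\eta$ with one particle moved from $x$ to $y$. For $K=1$ this is the exclusion process of Liggett(1985) with $p(x,x+1)=p_x$ and $p(x+1,x)=q_x$. For $K\ge2$ it is called the $K$-exclusion process. We assume throughout that one of the following holds:
\begin{enumerate}
\item[(A)] $K=1$ and $q_x<p_x$ for all $x$;
\item[(B)] $K$ is arbitrary and $q_x=0$ for all $x$.
\end{enumerate}
Case (A) includes every periodic kernel with $p(x,x+1)=1-p(x,x-1)>1/2$.

Write $S(t)$ for the semigroup, $\mathcal I$ for the invariant measures, and $\mathcal S$ for the \textit{periodic} measures, those unchanged by the shift by $m$. Under a periodic measure the limit $\rho(\eta)=\lim n^{-1}\sum_{x=1}^n\eta(x)$ exists. We say that the measure \textit{has density} $\rho$ if $\rho(\eta)=\rho$ almost surely. The \textit{flux} of a measure $\mu$ is
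\[
\text{flux}(\mu)=p_0\,\mu\{\eta(0)>0,\eta(1)<K\}-q_0\,\mu\{\eta(1)>0,\eta(0)<K\}.
\]

For $K=1$ and constant rates, Liggett(1976) showed that the extremal invariant measures are the homogeneous product measures together with the reversible blocking measures. The blocking measures survive when the rates vary. The homogeneous product measures remain invariant only if $p_x-q_x$ is constant (see Theorem 1 of Bramson and Liggett(2005)). Jung(2003) gave conditions under which all invariant measures are reversible, and asked whether a nonreversible one exists when the bias is uniformly positive. Chayes and Liggett(2007) gave sufficient conditions for the existence and for the nonexistence of such a measure. These results do not say what replaces the one-parameter family of product measures.

The same difficulty arises for $K\ge2$, already with constant rates. Sepp\"al\"ainen(1999) proved a hydrodynamic limit in case (B) with a concave flux function. He left open whether that function is strictly concave and whether each density has an equilibrium. For general attractive systems, Bahadoran, Guiol, Ravishankar and Saada(2006, 2014) showed that the densities of the extremal homogeneous invariant measures form a closed set. Their flux function is defined by linear interpolation across the gaps of this set. A gap would be a range of densities at which the system separates into two phases, and as far as we know it has not been ruled out in the models above unless the invariant measures are explicit. Our main result is that there are no gaps.

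\begin{theorem}\label{main}
For each $\rho\in[0,K]$ there is exactly one measure $\mu_\rho\in\mathcal I\cap\mathcal S$ of density $\rho$. The family $\{\mu_\rho\}$ is weakly continuous and stochastically increasing, and
\[
(\mathcal I\cap\mathcal S)_e=\{\mu_\rho:0\le\rho\le K\}.
\]
The function $\rho\mapsto\textnormal{flux}(\mu_\rho)$ is strictly concave and vanishes only at $0$ and $K$.
\end{theorem}

In particular $\mu_\rho$ is nonreversible for $0<\rho<K$. We also find the domains of attraction of these measures within $\mathcal S$.

\begin{theorem}\label{conv}
If $\mu\in\mathcal S$ then $\mu S(t)$ converges weakly to $\int\mu_{\rho(\eta)}\,\mu(d\eta)$ as $t\to\infty$.
\end{theorem}

Periodicity of the rates matters: with independent random rates the flux can be constant on an interval of densities (Bahadoran and Bodineau(2018)). We do not classify the invariant measures outside $\mathcal S$, and we do not treat periodic kernels in which some bonds are biased against the overall drift.

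Both theorems follow quickly from strict concavity of the flux. The analogous property in first and last passage percolation is differentiability of the limit shape. Bakhtin and Dow(2023) obtained it for polymers in continuous space from a shear symmetry, which the present models lack. Our argument runs as follows.

Suppose the flux is affine on an interval. The two endpoints of a maximal such interval carry invariant measures. In a suitable moving frame their height functions form a cone, which bounds the height of the process started from a step from below. Let $\delta$ be the size of the latter height at the tip of the cone after a long time. Since a sideways displacement has a linear cost, heights at points many multiples of $\delta$ apart are nearly independent. On the other hand, the ergodic theorem makes the two invariant height functions straight on the scale $\delta$. Together these facts force the rescaled heights to lie above a deterministic cone. Their excess over the cone then accumulates linearly in time, which contradicts a concentration estimate.

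Several tools are borrowed. Invariant measures at the ends of an affine piece are constructed as in Mairesse and Prabhakar(2003), and they play the part of the Busemann functions of Damron and Hanson(2014). The concentration and approximation bounds follow Kesten(1993) and Alexander(1997). Case (A) has no exact variational formula. We replace it by an inequality that combines the exponential transform of G\"artner(1988) with the label process of Bal\'azs and Sepp\"al\"ainen(2010).

Section \ref{heights} contains the coupling estimates and Section \ref{fluxsec} constructs the flux function. Strict concavity is proved in Section \ref{strict}. Section \ref{domains} deduces the two theorems.

\section{Height functions and the basic coupling}\label{heights}
The letter $C$ denotes a constant that may change from line to line and never depends on a time parameter. We write $O_P(a)$ for a family of random variables which is tight after division by $a$.

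A \textit{profile} is a function $f:\Z\to\R$ with $|f(x)-f(x-1)|\le K$, extended to $\R$ by linear interpolation. It is a \textit{height function} of $\eta$ if $f(x)-f(x-1)=K-2\eta(x)$. Every profile is within $2$ of a height function, as one sees by rounding $f(x)$ down to $Kx+2\Z$.

Attach to each $x\in\Z$ an \textit{up} Poisson clock of rate $p_x$ and a \textit{down} clock of rate $q_x$. When one of them rings, $f(x)$ is replaced by
\[
\min\{f(x)+2,\ f(x-1)+K,\ f(x+1)+K\}\quad\text{or}\quad\max\{f(x)-2,\ f(x-1)-K,\ f(x+1)-K\}
\]
respectively. On height functions these moves are the jumps across the bond $(x,x+1)$, so running all profiles with the same clocks gives the basic coupling. Let $T_{s,t}f$ be the result of applying the rings in $(s,t]$ to $f$. The following properties are standard.
\begin{enumerate}
\item[(P1)] $T_{s,t}$ is monotone and commutes with adding constants. Its values increase when an up ring is added and decrease when a down ring is added.
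\item[(P2)] If $f,g$ are height functions and $f-g$ is nondecreasing, then so is $T_{s,t}f-T_{s,t}g$. This is attractiveness.
\item[(P3)] $T_{0,t}f(0)$ depends only on $f$ and the rings in $[-\Gamma,\Gamma]$. Here $\Gamma$ is a function of the clocks with $P(\Gamma>R)\le Ce^{-R}$ for $R\ge C_0t$ and $t\ge1$.
\item[(P4)] The law of the clocks is invariant under time shifts and under shifts by $m$. As profiles are Lipschitz, any other shift in space changes the heights considered below by at most $C$, in a suitable coupling.
\end{enumerate}

The \textit{wedge} with tip $x\in\R$ is $w_x(z)=K|z-x|$, $z\in\Z$. Set $d(x,s;y,t)=T_{s,t}w_x(y)$. This is $K$-Lipschitz in $x$ and in $y$. Since $f\le f(x)+w_x$, we have
\begin{equation}\label{tri}
T_{s,t}f(y)\le f(x)+d(x,s;y,t).
\end{equation}

In case (B) the map $T_{s,t}$ commutes with minima, because an up ring does. The next computation is our substitute for this in case (A).

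Suppose $K=1$. Choose $r\in(0,1)$ with $q_x\le rp_x$ for all $x$, and write $Z_f=r^{f/2}$. Given that a clock rings at $x$, it is the up clock with probability at least $1/(1+r)$. For a height function $h$, the new value of $Z_h(x)$ therefore has conditional mean at most
\begin{equation}\label{gart}
\frac{\sqrt r}{1+r}\,[Z_h(x-1)+Z_h(x+1)].
\end{equation}
Indeed, if $h(x\pm1)=a$ the mean is at most $[r^{(a+1)/2}+r\cdot r^{(a-1)/2}]/(1+r)$. If $h(x-1)\neq h(x+1)$, the ring does nothing and $Z_h(x)$ equals (\ref{gart}).

Now let $g,h,b$ be height functions evolving with the same clocks, with $g-h$ and $h-b$ nondecreasing. Call a ring at $x$ \textit{hidden} if, just before it, $g$ has slope $1$ and $b$ has slope $-1$ on $[x-1,x+1]$. A hidden ring moves neither $g$ nor $b$. Let $\mathcal G$ be generated by the times and places of all rings and by the types (up or down) of those that are not hidden. Then $g$ and $b$ are $\mathcal G$-measurable, and given $\mathcal G$ the hidden types are independent with their original laws. We claim that for $\mathcal G$-measurable $\alpha\ge0$, \textit{every ring preserves the inequality}
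\begin{equation}\label{super}
E[Z_h\mid\mathcal G]\le Z_g+\alpha Z_b\quad\text{on }\Z.
\end{equation}
At a hidden ring this follows from (\ref{gart}), which is an equality for $g$ and $b$. After any other ring at $x$, the function $g-b$ is constant on one of the two edges at $x$, and $\mathcal G$ determines such an edge. The functions $g-h$ and $h-b$ are then constant on it too. So the inequality at $x$ is a $\mathcal G$-measurable multiple of the inequality at a neighbor, which has not changed.

For a closed interval $I$ let $f_I=\inf_{x\in I}[f(x)+w_x]$.

\begin{lemma}\label{split}
Cut $\R$ into $n$ closed intervals $I_1,\dots,I_n$. For every profile $f$ and all $t\ge0$, $y\in\R$,
\[
T_{0,t}f(y)\ge\min_jT_{0,t}f_{I_j}(y)-\Err,\qquad\text{where }\Err\ge0\text{ and }\|\Err\|_2\le Cn.
\]
\end{lemma}

\begin{proof}
At the cost of a constant, we may assume that $y$ and the cut points are integers and that $f$ is a height function. Since $f=\min_jf_{I_j}$, there is then no error in case (B).

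In case (A) take first $n=2$, and start $g,h,b$ from $f_{I_1},f,f_{I_2}$. Then (\ref{super}) holds initially with $\alpha=1$. It holds at time $t$ if the clocks outside a finite interval are switched off. By (P3) and Fatou's lemma,
\[
E\left[\frac{Z_h(y)}{Z_g(y)+Z_b(y)}\right]\le1
\]
at time $t$ for the full process. Thus the error satisfies $Er^{-\Err/2}\le2$. For general $n$, apply this to $f_{I_1\cup\dots\cup I_j}$, cut at the left end of $I_j$, for $j=2,\dots,n$, and add the errors.
\end{proof}

The next lemma says that the evolution of one wedge is not helped by the clocks in the region where another wedge has taken over.

\begin{lemma}\label{local}
Let $g_0$ and $b_0$ be wedges with integer tips, plus constants. Suppose $g_0-b_0$ is less than $-2K$ near $-\infty$ and positive near $+\infty$. Let $g_t,b_t$ evolve with the clocks $\omega$. Let $g'_t$ evolve from $g_0$ with clocks $\omega'$ that have the same rings as $\omega$ at all $(x,t)$ with $g_{t-}(x)<b_{t-}(x)$. Then, uniformly in $g_0,b_0$, $y$ and $t\ge2$,
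\[
\min\{g'_t(y),\ b_t(y)-C\log t\}\le g_t(y)+O_P(1).
\]
\end{lemma}

\begin{proof}
Note that $g-b$ is nondecreasing, and that only finitely many rings move any of the profiles in this proof. Let $\bar g$ start from $g_0$ and evolve with $\omega$, with the following \textit{reset} at time $0$ and after each ring. Find the first integer $\beta$ with $\bar g(\beta)\ge b(\beta)-2K$, and replace $\bar g(x)$ by $\bar g(\beta)+K(x-\beta)$ for $x>\beta$.

A reset raises $\bar g$ and only removes particles. Hence $\bar g\ge g$, and $\bar g-g$ and $\bar g-b$ are nondecreasing. In particular a reset changes $\bar g$ only at points where $\bar g\ge b-2K$.

For $x\le\beta$ we have $g(x)\le\bar g(x)<b(x)$, so $\omega$ and $\omega'$ agree there. Rings to the right of $\beta$ do not move $\bar g$. They also cannot lift $g'$ above $\bar g$, because $\bar g$ has the largest possible slope there. By induction over the rings, $g'\le\bar g$ at all times. It remains to prove the lemma with $\bar g$ in place of $g'$.

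In case (B), resets do not change $\min\{\bar g,b-2K\}$. This profile therefore evolves by $T$, and it stays below $g$.

In case (A), apply (\ref{super}) to the triple $\bar g,g,b$. The resets are $\mathcal G$-measurable. Where a reset changes $\bar g$, the old value of $Z_{\bar g}$ was at most $r^{-1}Z_b$, so (\ref{super}) survives the reset if $\alpha$ is increased by $r^{-1}$. After time $0$, only a ring at $\beta-1$ or $\beta$ can be followed by a reset that changes $\bar g$. Hence at time $t$ we have (\ref{super}) with $E\alpha\le Ct$. Markov's inequality gives $Z_g(y)\le O_P(1)\max\{Z_{\bar g}(y),tZ_b(y)\}$, and we take logarithms.
\end{proof}

\begin{lemma}\label{conc}
For every profile $f$ and $t\ge1$, $\|T_{0,t}f(y)-ET_{0,t}f(y)\|_{20}\le Ct^{11/20}$.
\end{lemma}

\begin{proof}
Resample the clocks in one time interval of length at most one. At the end of this interval, the profile at $x$ changes by at most twice the number of old and new rings at $x$. By (P1) and (P3), $T_{0,t}f(y)$ changes by at most the maximum of these numbers over the range of dependence of the later clocks. This maximum has $L^{20}$ norm at most $C\log(1+t)$. Burkholder's inequality, for the martingale that reveals these intervals in order, gives the bound $C\sqrt t\log(1+t)$.
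\end{proof}

\section{The flux function}\label{fluxsec}
For $|\theta|\le K$ let $l_\theta(x)=\theta x$ and $G_t(\theta)=ET_{0,t}l_\theta(0)$. The slope $\theta$ corresponds to the density $(K-\theta)/2$.

\begin{prop}\label{H}
The limit $H(\theta)=\lim G_t(\theta)/t$ exists. The function $H$ is continuous and concave, with $H(\pm K)=0$ and $H(0)>0$. For each $\theta$ and each integer $t\ge1$ there is an $x$ such that
\begin{equation}\label{rate}
\theta x+Ed(x,0;0,t)\le tH(\theta)+Ct^{3/5}.
\end{equation}
\end{prop}

\begin{proof}
By (P4) and Lemma \ref{conc}, $T_{0,t}l_\theta(y)=G_t+\theta y+e(y)$ with $\|e(y)\|_{20}\le Ct^{11/20}$. Run the process for a further time $s\ge1$. By (P1) and (P3), with $\Gamma$ independent of $e$,
\[
|G_{t+s}-G_t-G_s|\le E\max_{|y|\le\Gamma}|e(y)|\le C(s+t)^{3/5}.
\]
Taking $s=t$ shows that $2^{-j}G_{2^jt}$ converges to a limit within $Ct^{3/5}$ of $G_t$. The limit is additive in the integer $t$, so it has the form $tH(\theta)$. As $|G_t-G_{\lfloor t\rfloor}|\le C$, we get $G_t/t\to H$. By (P3), $H$ is Lipschitz.

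Let $R=\lceil C_0t\rceil$ and
\[
M_t(\theta)=E\min_{x\in\Z,\,|x|\le R}[\theta x+d(x,0;0,t)].
\]
This is concave in $\theta$, and $G_t\le M_t$ by (\ref{tri}). For a reverse bound, apply Lemma \ref{split} to $l_\theta$ with about $\sqrt t$ integer cut points spread evenly from $-R$ to $R$. For a bounded interval $I$ and $x\in I$,
\begin{equation}\label{piece}
f_I\ge f(x)+w_x-2K|I|.
\end{equation}
On $\{\Gamma\le R\}$ the two unbounded pieces act exactly like wedges with tips $\pm R$. The event $\{\Gamma>R\}$ contributes at most $C$, since $d(0,0;0,t)-T_{0,t}l_\theta(0)$ is at most twice the number of rings at $0$. Hence $M_t\le G_t+C\sqrt t$, and $H=\lim M_t/t$ is concave. By Lemma \ref{conc}, exchanging the minimum and the expectation in $M_t$ costs at most $Ct^{3/5}$. This gives (\ref{rate}).

The profiles $l_{\pm K}$ never move, so $H(\pm K)=0$. In case (A), start from the height function that alternates between $0$ and $1$. By (\ref{gart}) and $2\sqrt r<1+r$, the quantity $\max_xEZ_{h_t}(x)$ decays exponentially. Jensen's inequality then gives $H(0)>0$. In case (B) the heights started from $l_0$ dominate those of the process with $K=1$ and the same clocks, which belongs to case (A).
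\end{proof}

\begin{lemma}\label{cesaro}
Let $\mu\in\mathcal S$ have density $\rho$. Suppose $\theta=K-2\rho$ is not an interior point of an interval on which $H$ is affine. Then every limit point $\bar\mu$ of $t^{-1}\int_0^t\mu S(s)\,ds$ as $t\to\infty$ lies in $\mathcal I\cap\mathcal S$, has density $\rho$, and has flux $H(\theta)/2$.
\end{lemma}

\begin{proof}
Start from any $\nu\in\mathcal S$ and put $\Theta=K-2\rho(\eta)$. By the ergodic theorem, $h_0(x)/x\to\Theta$ as $|x|\to\infty$. Comparing $h_0$ with $l_\Theta$ by (P1) and (P3), we get
\begin{equation}\label{avg}
\frac2t\int_0^t\text{flux}(\nu S(s))\,ds=\frac1tE[h_t(0)-h_0(0)]\longrightarrow\int H(\Theta)\,d\nu.
\end{equation}
The measure $\bar\mu$ is invariant and periodic. The expected number of particles in a period is conserved, so $\int\Theta\,d\bar\mu=\theta$. Applying (\ref{avg}) to $\mu$ and then to $\bar\mu$ gives
\[
H(\theta)=2\,\text{flux}(\bar\mu)=\int H(\Theta)\,d\bar\mu.
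\]
This is equality in Jensen's inequality, so $H$ is affine on the convex hull of the support of $\Theta$. By the assumption on $\theta$, we have $\Theta=\theta$ almost surely.
\end{proof}

\section{Strict concavity}\label{strict}
\begin{theorem}\label{sc}
The function $H$ is strictly concave.
\end{theorem}

We assume throughout this section that the theorem is false. Let $[\theta_0-c,\theta_0+c]$, with $c>0$, be a maximal interval on which $H$ is affine. Write $H(\theta)=H_0-v(\theta-\theta_0)$ there. Lemma \ref{cesaro}, applied to product measures, gives two measures in $\mathcal I\cap\mathcal S$ with slopes $\theta_0\pm c$. Let $h^\pm_t$ be the corresponding height processes, with $h_0^\pm(0)=0$, driven by the same clocks as $d$.

We pass to a moving frame and remove the linear terms. For any evolving profile $h_t$ put
\begin{align*}
\tilde h_t(y)&=h_t(y+vt)-\theta_0(y+vt)-H_0t,\\
\tilde d(x,s;y,t)&=d(x+vs,s;y+vt,t)-\theta_0(y-x+v(t-s))-H_0(t-s).
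\end{align*}
These are $2K$-Lipschitz in each space variable, and (\ref{tri}) becomes
\begin{equation}\label{tri2}
\tilde h_t(y)\le\tilde h_s(x)+\tilde d(x,s;y,t).
\end{equation}
The main quantities are
\[
X(s,t)=\tilde d(0,s;0,t),\qquad \delta_t=1+E[X(0,t)_+],\qquad u_t^\pm=\tilde h_t^\pm(0).
\]
Stationarity gives $Eh_t^\pm(x)=tH(\theta_0\pm c)+(\theta_0\pm c)x+O(1)$. Since $u_t^\pm\le X(0,t)$, it follows that
\begin{equation}\label{mean}
|E\tilde h_t^\pm(y)\mp cy|\le C\qquad\text{and}\qquad E|u_t^\pm|\le C\delta_t.
\end{equation}
By stationarity and the ergodic theorem, for each $\epsilon>0$ we have, uniformly in $t$,
\begin{equation}\label{flat}
\sup_y\Big(|\tilde h_t^\pm(y)-u_t^\pm\mp cy|-\epsilon|y|\Big)=O_P(1).
\end{equation}

We need two more quantities. Let
\[
\xi(s,t)=\sup_y\Big(\frac c2|y|-\tilde d(0,s;y,t)\Big)_+,
\]
and let $Y(s,t)=\tilde h_t(0)$ for the process started at time $s$ from $\tilde h_s\equiv0$.

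\begin{lemma}\label{cone}
Both $\xi(s,t)$ and $Y(s,t)_-$ are $O_P(\delta_{t-s})$. If $0\le s\le t$ and $[-a,a]$ is cut into $n$ intervals of length at most $\kappa$, then
\begin{align}\label{restart}
\tilde d(0,0;y,t)\ge\min\Big\{&\inf_{|x|\le a}[\tilde d(0,0;x,s)+\tilde d(x,s;y,t)]-2K\kappa,\\
&\ \frac{ca}2-\xi(0,s)+Y(s,t)-2K|y|\Big\}-\Err,\nonumber
\end{align}
where $\|\Err\|_2\le Cn$.
\end{lemma}

\begin{proof}
For the first claim we may take $s=0$, by (P4). Since $\tilde d(0,0;y,t)\ge\tilde h_t^\pm(y)$, the bound on $\xi$ follows from (\ref{mean}) and (\ref{flat}). By (\ref{flat}) at time $0$,
\[
(l_{\theta_0})_{(-\infty,0]}\ge h_0^+-O_P(1)\qquad\text{and}\qquad(l_{\theta_0})_{[0,\infty)}\ge h_0^--O_P(1).
\]
So Lemma \ref{split} gives $Y(0,t)\ge\min\{u_t^+,u_t^-\}-O_P(1)$.

For (\ref{restart}), condition on the clocks up to time $s$ and apply Lemma \ref{split} to the profile $\tilde d(0,0;\cdot,s)$. Use the $n$ given intervals and the two remaining half-lines. The bounded pieces are handled by (\ref{piece}). In the moving frame, each unbounded piece is everywhere at least $ca/2-\xi(0,s)$.
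\end{proof}

\begin{lemma}\label{size}
Along the integers, $\delta_t\le Ct^{3/5}$ and $\limsup_{t\to\infty}\delta_t/\log t>0$.
\end{lemma}

\begin{proof}
By (\ref{rate}) and (P4) there is a $y$ with $E\tilde d(0,0;y,t)\le Ct^{3/5}$. By (\ref{tri2}) and (\ref{mean}) the same expectation is at least $c|y|-C$, so $|y|\le Ct^{3/5}$. The Lipschitz property gives $EX(0,t)\le Ct^{3/5}$, and Lemma \ref{conc} gives the first claim.

Since $H$ is concave, nonnegative and not identically zero, at least one of $H(\theta_0\pm c)$ is positive. We treat $H(\theta_0+c)=H_0-vc>0$; the other case is the same with $h^-$ in place of $h^+$.

Let $k$ be a large integer. Let $B_i$ be the event that the up clock at the integer nearest to $vik$ is silent during $(ik,(i+1)k]$. These events are independent, with probabilities between $e^{-k\max p_x}$ and $e^{-k\min p_x}$. Choose $n$ so that $\Sigma=\sum_{i=0}^{n-1}P(B_i)$ lies in $[1/4,1/2]$, and put $t=nk$. Then $\log t\le Ck$.

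On $B_i$ the height at that integer does not increase, which means that
\[
\tilde h^+_{(i+1)k}(-vk)\le\tilde h^+_{ik}(0)-H_0k+C.
\]
By (\ref{tri2}), on $B_i$,
\[
\tilde h_t^+(-vk)\le Q_i-H_0k+C,\qquad Q_i=X(0,ik)+\tilde d(-vk,(i+1)k;-vk,t).
\]
The variable $Q_i$ is independent of $B_i$. With $\bar\delta=\max\{\delta_s:s=0,\dots,t\}$ we have $P(Q_i\le C\bar\delta)\ge1/2$. By Bonferroni's inequality, the probability that $B_i\cap\{Q_i\le C\bar\delta\}$ occurs for some $i$ is at least $(\Sigma-\Sigma^2)/2\ge1/16$.

By (\ref{flat}), $k^{-1}[\tilde h_t^+(-vk)-u_t^+]\to-cv$ in probability as $k\to\infty$. So for large $k$,
\[
P\big(u_t^+\le C\bar\delta-(H_0-vc)k/2\big)\ge1/32.
\]
Together with (\ref{mean}) this gives $\bar\delta\ge k/C\ge(\log t)/C$, and the second claim follows.
\end{proof}

We can now choose the scales on which to work. Take integers $t_j\to\infty$ with $\delta_{t_j}\ge(\log t_j)/C$. Let $\ell=\ell_j$ maximize $\delta_t/t^{3/4}$ over the integers $t\ge t_j$, and write $\delta=\delta_\ell$. For large $j$,
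\begin{equation}\label{good}
\delta\ge(\log\ell)/C\qquad\text{and}\qquad\delta_{n\ell}\le n^{3/4}\delta\quad\text{for all }n\ge1.
\end{equation}
All limits in $\ell$ below are along this sequence or a subsequence of it.

\begin{lemma}\label{ui}
The random variables $X(0,\ell)_+/\delta$ are uniformly integrable.
\end{lemma}

\begin{proof}
We show that an exceptionally large value in any one of $n$ consecutive time intervals cannot be avoided. Fix $n$, and let $t=n\ell$, $s=i\ell$, $s'=s+\ell$ with $0\le i<n$.

The profile $\tilde d(0,s;y,s')$ is at least $X(s,s')-2K|y|$ and at least $c|y|/2-\xi(s,s')$. Average these bounds with weights $\alpha=c/(c+4K)$ and $1-\alpha$. This shows that the profile is everywhere at least $\alpha X(s,s')-\xi(s,s')$. By (P1),
\[
X(s,t)\ge\alpha X(s,s')-\xi(s,s')+Y(s',t).
\]
Next use (\ref{restart}) with $y=0$ and the single interval $[-a,a]$. By the Lipschitz property,
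\[
X(0,t)\ge\min\{X(s,t)-8Ka,\ Y(s,t)+ca/2\}-\xi(0,s)-\Err_i,
\]
where $\|\Err_i\|_2\le C$. Given $\lambda>0$, take $a=\alpha\lambda/(16K)$ and $\gamma=c\alpha/(160K)$. Define
\begin{align*}
F_i&=\{X(s,s')\ge\lambda\},\\
A_i&=\{\xi(0,s),\ \xi(s,s'),\ -Y(s,t),\ -Y(s',t)\text{ are all at most }\gamma\lambda\}.
\end{align*}
The two displayed bounds show that $X(0,t)\ge\gamma\lambda$ on $F_i\cap A_i\cap\{\Err_i\le\gamma\lambda\}$.

By Lemma \ref{cone}, (\ref{good}) and Markov's inequality, there is an $M=M(n)$ such that $P(A_i)\ge1/2$ and $\sum_iP(F_i)\le1/2$ whenever $\lambda\ge M\delta$. By (P1), both $F_i$ and $A_i$ are increasing in the up rings and decreasing in the down rings. Such events are positively correlated by the Harris inequality (Theorem 20.4 in Last and Penrose(2017)), so $P(F_i\cap A_i)\ge P(F_i)/2$. The $F_i$ are independent, so Bonferroni's inequality and (P4) give
\[
P(X(0,n\ell)\ge\gamma\lambda)\ge\frac n4P(X(0,\ell)\ge\lambda+C)-\frac{Cn}{\lambda^2}.
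\]
Integrate over $\lambda\ge M\delta$ and use (\ref{good}). Since $\delta\to\infty$,
\[
\limsup_{\ell}E\big(X(0,\ell)/\delta-M-1\big)_+\le4\gamma^{-1}n^{-1/4}.
\]
As $\gamma$ does not depend on $n$, this proves the lemma.
\end{proof}

We now scale time by $\ell$, and both space and height by $\delta$. The functions
\[
\delta^{-1}\tilde d(\delta x,(i-1)\ell;\delta y,i\ell)\qquad\text{and}\qquad\delta^{-1}\tilde d(0,0;\delta y,n\ell)
\]
are $2K$-Lipschitz in each variable. Their values at the origin are tight, by (\ref{mean}) and (\ref{good}). Along a subsequence they converge in law, locally uniformly and jointly with $u_\ell^\pm/\delta$. Call the limits $D_i(x,y)$, $W_n(y)$ and $U^\pm$. They have the following properties.
\begin{enumerate}
\item[(i)] The $D_i$ are independent and identically distributed, and their law is invariant under $(x,y)\mapsto(x+z,y+z)$.
\item[(ii)] $E[D_1(0,0)_+]=1$ and $E[W_n(0)_+]\le n^{3/4}$.
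\item[(iii)] $D_1(x,y)\ge U^\pm\pm c(y-x)$ for all $x,y$, and $EU^\pm\ge0$.
\item[(iv)] $W_1(y)=D_1(0,y)$ and $W_{n+1}(y)\ge\inf_x[W_n(x)+D_{n+1}(x,y)]$.
\end{enumerate}
Property (i) comes from (P4), and (ii) from Lemma \ref{ui}, (\ref{good}) and Fatou's lemma. The inequality in (iii) is the limit of (\ref{tri2}) for $h^\pm$, using (\ref{flat}) at times $0$ and $\ell$. Since $u_\ell^\pm\le X(0,\ell)$, Lemma \ref{ui} and Fatou's lemma give $EU^\pm\ge\limsup Eu^\pm_\ell/\delta=0$.

For (iv), use (\ref{restart}) with $s=n\ell$, $t=(n+1)\ell$, $a=R\delta$ and $\kappa=\epsilon\delta$. The error $\Err/\delta$ tends to $0$ in probability. The second entry of the minimum is at least $cR\delta/2-O_P(\delta)$, so it is irrelevant outside an event of probability tending to $0$ as $R\to\infty$. Now let $\epsilon\to0$.

The key step is to remove the random terms $U^\pm$ from (iii).

\begin{lemma}\label{det}
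Almost surely, $D_1(x,y)\ge c|y-x|$ for all $x,y$.
\end{lemma}

\begin{proof}
Fix $y$ and consider the stationary process $V(x)=D_1(x,x+y)$. We first show that for every $a\in\R$,
\begin{equation}\label{mix}
P(V(-R)\le a,\ V(R)\le a)\longrightarrow P(V(0)\le a)^2\qquad\text{as }R\to\infty.
\end{equation}

Let $g$ and $b$ be the evolving wedges given by
\[
\tilde g_t=\tilde d(-R\delta,0;\cdot,t),\qquad\tilde b_t=\tilde d(R\delta,0;\cdot,t),
\]
with $R\delta$ rounded to an integer. Since $|\theta_0|+c\le K$, the difference $g_0-b_0$ is at most $-cR\delta$ near $-\infty$ and at least $cR\delta$ near $+\infty$.

Let $\omega$ denote the clocks, and let $\omega^*$ be an independent copy. Define $\omega'$ to be $\omega$ on $\{(x,t):g_{t-}(x)<b_{t-}(x)\}$ and $\omega^*$ elsewhere. Define $\omega''$ by the opposite choice. The switching is predictable, so all the counting processes in $\omega'$ and $\omega''$ have the original compensators and no common jumps. By the martingale characterization of Poisson processes, $\omega'$ and $\omega''$ are \textit{independent} copies of $\omega$.

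Compute $\delta^{-1}\tilde d(-R\delta,0;(y-R)\delta,\ell)$ with the clocks $\omega'$, and $\delta^{-1}\tilde d(R\delta,0;(y+R)\delta,\ell)$ with $\omega''$. Along a further subsequence these converge, jointly with the earlier variables, to $V'$ and $V''$. These limits are independent, and each has the law of $V(0)$. Since $\log\ell\le C\delta$, Lemma \ref{local} gives
\[
\min\{V',\ D_1(R,y-R)-C\}\le V(-R)\quad\text{a.s.},
\]
with $C$ independent of $R$. By (iii), $D_1(R,y-R)\ge U^-+c(2R-y)$, while the law of $V(-R)$ does not depend on $R$. Hence $P(V'>V(-R))\to0$ as $R\to\infty$. The mirror image of Lemma \ref{local} shows in the same way that $P(V''>V(R))\to0$.

Because $V'$ and $V(-R)$ have the same law,
\[
P(V'\le a<V(-R))=P(V(-R)\le a<V')\longrightarrow0.
\]
So the events $\{V'\le a\}$ and $\{V(-R)\le a\}$ differ by a set of vanishing probability. The same holds for $V''$ and $V(R)$, and (\ref{mix}) follows from the independence of $V'$ and $V''$.

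By (\ref{mix}), $n^{-1}\sum_{x=1}^n1\{V(x)\le a\}$ converges to $P(V(0)\le a)$ in $L^2$. If this probability is positive, then almost surely $V(x)\le a$ for some $x$. By (iii), $U^\pm\pm cy\le a$ almost surely, and taking expectations gives $c|y|\le a$. Thus $V(0)\ge c|y|$ almost surely. Stationarity and continuity finish the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sc}]
By (ii) there is a $\kappa>0$ with $P(D_1(0,0)\ge\kappa)\ge\kappa$. We will show that $P(W_n(0)<\epsilon n)\to0$ for some $\epsilon>0$, which contradicts the second part of (ii).

Suppose $W_n(0)<\epsilon n$. By (iv) there are points $x_0=0,x_1,\dots,x_n=0$ with
\begin{equation}\label{cheap}
\sum_{i=1}^nD_i(x_{i-1},x_i)<\epsilon n.
\end{equation}
By Lemma \ref{det}, every term is nonnegative and $\sum|x_i-x_{i-1}|<\epsilon n/c$.

Let $a=\kappa/(8K)$ and $z_0=0$. Put $z_i=z_{i-1}$ if $|x_i-z_{i-1}|\le a$, and otherwise let $z_i$ be a point of $a\Z$ nearest to $x_i$. Then $|x_i-z_i|\le a$ for all $i$. From one change of $z$ to the next, $x$ moves by at least $a/2$, and the jump of $z$ exceeds this displacement by at most $a$. Therefore
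\begin{equation}\label{tv}
\sum_{i=1}^n|z_i-z_{i-1}|\le3\epsilon n/c.
\end{equation}
The number of sequences in $a\Z$ that start at $0$ and satisfy (\ref{tv}) is at most $e^{\phi(\epsilon)n}$, where $\phi(\epsilon)\to0$ as $\epsilon\to0$.

For each fixed sequence, (i) and Chernoff's bound show that at least $\kappa n/2$ indices satisfy $D_i(z_i,z_i)\ge\kappa$, except with probability $e^{-\kappa n/8}$. If $\phi(\epsilon)<\kappa/8$, this holds for all the sequences at once with probability tending to one.

By (\ref{tv}), at most $3\epsilon n/(ca)$ indices have $z_i\ne z_{i-1}$. At each of the others,
\[
D_i(x_{i-1},x_i)\ge D_i(z_i,z_i)-4Ka=D_i(z_i,z_i)-\kappa/2.
\]
So the sum in (\ref{cheap}) is at least $\big(\kappa/2-3\epsilon/(ca)\big)\kappa n/2$. For small $\epsilon$ this exceeds $\epsilon n$, and (\ref{cheap}) is impossible.
\end{proof}

\section{Invariant measures and their domains of attraction}\label{domains}
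With strict concavity in hand, the rest is the coupling argument of Liggett(1976).

\begin{proof}[Proof of Theorems \ref{main} and \ref{conv}]
By Theorem \ref{sc}, Lemma \ref{cesaro} applies at every density. For each $\rho$ it provides a measure $\mu_\rho\in\mathcal I\cap\mathcal S$ of density $\rho$ and flux $H(K-2\rho)/2$. The claims about the flux follow, since $H(\pm K)=0$.

Let $\mu\in\mathcal S$ have density $\rho$. Start $\eta_t$ and $\zeta_t$ independently from $\mu$ and $\mu_\rho$, run them with the same clocks, and set
\[
e(t)=\sum_{x=1}^mE|\eta_t(x)-\zeta_t(x)|.
\]
A ring at $x$ never increases $|\eta(x)-\zeta(x)|+|\eta(x+1)-\zeta(x+1)|$. By periodicity, $e(0)-e(t)$ is the expected total decrease caused by the rings at $1,\dots,m$ up to time $t$. In particular $e$ is nonincreasing.

Let $\nu$ be a limit point of the Cesaro averages of the law of the pair. It is periodic and invariant for the coupled process, so under $\nu$ almost surely no ring causes a decrease. Suppose that with positive probability $\eta-\zeta$ takes both signs on some fixed interval $[x,y]$. With positive probability, during one unit of time, the clocks at $x-1$ and $y$ are silent and up rings push all particles in $[x,y]$ as far right as they can go. Afterwards $\eta$ and $\zeta$ are ordered on $[x,y]$, so some ring has caused a decrease. This contradiction shows that $\eta\le\zeta$ or $\eta\ge\zeta$, $\nu$-almost surely.

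Both marginals of $\nu$ have density $\rho$, the first by Lemma \ref{cesaro}. The ergodic theorem now gives $\eta=\zeta$, $\nu$-almost surely. Since $e$ is monotone, $e(t)\to0$, and hence $\mu S(t)\to\mu_\rho$. Taking $\mu$ invariant proves that $\mu_\rho$ is unique.

For $\rho<\rho'$, start the coupling from ordered product measures of these densities and let $t\to\infty$. We obtain a periodic coupling of $\mu_\rho$ and $\mu_{\rho'}$ that is ordered and has $m(\rho'-\rho)$ discrepancies per period on average. This gives monotonicity and continuity.

Theorem \ref{conv} for general $\mu\in\mathcal S$ follows by conditioning on $\rho(\eta)$. In particular every measure in $\mathcal I\cap\mathcal S$ is a mixture of the $\mu_\rho$. Each $\mu_\rho$ is extremal in $\mathcal I\cap\mathcal S$, because any component of it has density $\rho$.
\end{proof}

\end{document}
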